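\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,fullpage}
\usepackage[colorlinks]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\Ga}{\mathbb{G}_a}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
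\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Sidon sets in groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that every finite simple group $G$ of Lie type contains a set of
  $\gg |G|^{1/2}$ elements whose products $xy$ are all distinct, with an
  absolute implied constant. When the field of definition grows, the set has
  $(1-o(1))|G|^{1/2}$ elements, uniformly in the rank, which is best possible.
  This settles, for these groups, the problem of Babai and S\'os on the size
  of Sidon sets of the first kind. The sets are built from the big Bruhat cell
  of a parabolic subgroup.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In~\cite{bs}, Babai and S\'os extended the notion of Sidon set to arbitrary
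groups. A subset $A$ of a group $G$ is a \emph{Sidon set of the first kind} if
$xy\neq zw$ whenever $x,y,z,w\in A$ and at least three of them are distinct.
They proved that every group of order $n$ contains such a set of size
$\gg n^{1/3}$, while counting products gives the upper bound $O(n^{1/2})$. The
problem of closing this gap goes back to their paper.

We will work with a stronger condition, due to Odlyzko and Smith~\cite{os}.

\begin{definition}
  A subset $A$ of a finite group $G$ is an \emph{$S_2$-set} if the map
  $(x,y)\mapsto xy$ is injective on $A\times A$. We denote by $M_2(G)$ the
  largest size of an $S_2$-set in $G$.
\end{definition}

An $S_2$-set is a Sidon set of the first kind, and $M_2(G)\leq |G|^{1/2}$.
Odlyzko and Smith found a family of solvable groups for which this bound has
the right order of magnitude. More recently, Byrne and Tait~\cite{bt}
constructed $S_2$-sets of size $|G|^{1/2-o(1)}$ in symmetric and alternating
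groups, and related these sets to extremal problems for directed graphs.

For a simple group of Lie type, a suitable coset of a maximal unipotent
subgroup is an $S_2$-set (see Remark~\ref{rm-coset}). In rank $r$ over
$\Ff_q$, this misses the upper bound by a factor of about $q^{r/2}$. For
$\PSL_2(q)$ it only recovers the exponent $1/3$, and we are not aware of an
earlier improvement of this exponent when $q$ is prime. Our main result
removes the loss in all cases.

\begin{theorem}\label{th-main}
  There exist absolute constants $c>0$ and $C>0$ with the following property.
  Let $G$ be a finite simple group of Lie type with
  parameter\footnote{\,The parameter is recalled in Section~\ref{sec-lie}. It
    is $q$ for $\PSL_n(q)$, $\mathrm{PSU}_n(q)$, $E_8(q)$, etc. For the Suzuki
    and Ree groups, it is the square root of the size of the field.}~$q$, of
  any rank.
  \begin{enumerate}[label=\textup{(\arabic*)}]
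  \item We have $c\,|G|^{1/2}\leq M_2(G)\leq |G|^{1/2}$.
  \item We have $M_2(G)\geq (1-Cq^{-1/800})\,|G|^{1/2}$. In particular,
    $M_2(G)\sim |G|^{1/2}$ as $q\to+\infty$, uniformly in the type and the
    rank of $G$.
  \end{enumerate}
\end{theorem}

With the classification of finite simple groups, this determines the exponent
in the problem of Babai and S\'os for all of them.

\begin{corollary}\label{cor-simple}
  The largest Sidon set of the first kind in a finite simple group $G$ has
  size $|G|^{1/2+o(1)}$ as $|G|\to+\infty$.
\end{corollary}

The sets of Theorem~\ref{th-main} are obtained from three ingredients:
\begin{itemize}
\item a subgroup $K$ and an element $a$ such that the double coset $KaK$ fills
  a large part of $G$; the fibers of the product map on $aK\times aK$ are then
  the orbits of the group $T=K\cap a^{-1}Ka$;
\item a large subset of $K$ on which $T\times T$ acts freely, by left and
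  right multiplication;
\item a \emph{splitting} of $T$, which is a rule to keep a proportion about
  $|T|^{-1/2}$ of $aK$ in such a way that at most one pair survives in each
  fiber.
\end{itemize}
We will take for $K$ a parabolic subgroup, so that $T$ is a Levi subgroup.

Two natural problems are not settled by our argument.

\begin{question}
  Does $M_2(G)\sim |G|^{1/2}$ also hold when $q$ is fixed and the rank tends
  to infinity? Does $\PSL_2(p)$ contain a set of size $p^{3/2-o(1)}$ whose
  quotients $x^{-1}y$, for $x\neq y$, are all distinct?
\end{question}

\begin{remark}
  We add a few comments on Theorem~\ref{th-main}.
  \begin{enumerate}
  \item The situation is expected to be very different for abelian groups.
    Eberhard and Manners~\cite{em} conjecture that Sidon sets of size
    $(1-o(1))n^{1/2}$ in abelian groups of order $n$ all come from projective
    planes, which would exclude most values of $n$.
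  \item The group $\PSL_2$ has dimension $3$, so a set of the required size
    cannot be the set of rational points of a subvariety of bounded degree.
    The missing half dimension comes from a torus, which we cut in two by
    writing discrete logarithms with two digits. This use of digits is
    classical for additive bases (see Rohrbach~\cite{ro}).
  \item In terms of graphs, part~(2) gives a Cayley digraph of $G$ of
    out-degree $(1-o(1))|G|^{1/2}$ in which every ordered pair of vertices is
    joined by at most one walk of length two, and almost every pair by exactly
    one.
  \item The problem of Babai and S\'os for arbitrary finite groups, and in
    particular for arbitrary abelian groups, is not resolved here.
  \end{enumerate}
\end{remark}

Sections~\ref{sec-cosets} and~\ref{sec-split} are elementary.
Sections~\ref{sec-lie} and~\ref{sec-classical} use the basic structure theory
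of groups of Lie type. The appendix treats $\PSL_2(q)$ directly with matrices,
and can be read first.

\subsection*{Notation}
We write $f\ll g$ or $f=O(g)$ if $|f|\leq Cg$ for an absolute constant $C$.
Algebraic groups are written in boldface, and are identified with their groups
of points over an algebraically closed field.

\section{Cosets of subgroups: products and collisions}\label{sec-cosets}

Let $G$ be a finite group, $K$ a subgroup of $G$, and $a\in G$. We put
\[
  T=K\cap a^{-1}Ka,\qquad t^*=ata^{-1}\quad (t\in T).
\]
Thus $t\mapsto t^*$ is an isomorphism from $T$ to a subgroup $T^*$ of $K$.

\begin{lemma}\label{lm-collision}
  Let $x,y,x',y'\in K$. Then $(ax)(ay)=(ax')(ay')$ if and only if there exists
  $t\in T$ such that $y'=ty$ and $x=x't^*$. In particular,
  $|KaK|=|K|^2/|T|$.
\end{lemma}

\begin{proof}
  The equation is equivalent to $a^{-1}(x'^{-1}x)a=y'y^{-1}$. If it holds,
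  the common value $t$ lies in both $a^{-1}Ka$ and $K$, and satisfies the two
  relations. The converse is immediate. It follows that the map
  $(x,y)\mapsto xay$ from $K\times K$ onto $KaK$ has fibers of size $|T|$.
\end{proof}

\begin{remark}\label{rm-coset}
  If $T$ is trivial, we recover the standard observation that the whole coset
  $aK$ is an $S_2$-set. This applies to a maximal unipotent subgroup of a
  group of Lie type, with $a$ conjugating it to the opposite one. It also
  applies in the alternating group of degree $n$, with $K$ the alternating
  group on a set of $\lfloor n/2\rfloor$ points and $a$ moving this set to a
  disjoint one. In this last case, $|K|=(n!)^{1/2-o(1)}$.
\end{remark}

When $T$ is not trivial, we look for a subset $X$ of $K$ such that no $t\neq1$
links two elements of $X$ on the left and also two elements of $X$ on the
right. The next definition describes this condition on a single free orbit.

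\begin{definition}
  A \emph{splitting} of a finite group $T$ is a subset $D\subset T\times T$
  such that, for all $s,s',r,r',t\in T$, the conditions
  \begin{equation}\label{eq-split}
    (s,s')\in D,\quad (ts,s')\in D,\quad (r,r')\in D,\quad (r,r't)\in D
  \end{equation}
  imply $t=1$. We denote by $\beta(T)$ the maximum of $|D|/|T|^{3/2}$ over all
  splittings of $T$.
\end{definition}

We say that $\omega\in K$ is \emph{free} if the map
$(s,s')\mapsto s\omega s'^*$ is injective on $T\times T$. Equivalently,
$s\omega s'^*=\omega$ holds only for $s=s'=1$. The set $\Omega$ of free
elements is the union of the double cosets $T\omega T^*$ of size $|T|^2$.

\begin{proposition}\label{pr-coset}
  With notation as above, we have
  \[
    M_2(G)\geq \beta(T)\,\frac{|\Omega|}{|K|}\,|KaK|^{1/2}.
  \]
\end{proposition}

\begin{proof}
  Let $D$ be a splitting of $T$ of maximal size, and let
  $\omega_1,\dots,\omega_N$ represent the double cosets contained in $\Omega$.
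  Every element of $\Omega$ is uniquely of the form $s\omega_js'^*$. Define
  \[
    X=\{s\omega_js'^*\,\mid\, 1\leq j\leq N,\ (s,s')\in D\}.
  \]
  By Lemma~\ref{lm-collision}, we have
  \[
    |X|=\frac{|\Omega|\,|D|}{|T|^2}=\beta(T)\frac{|\Omega|}{|T|^{1/2}}
    =\beta(T)\,\frac{|\Omega|}{|K|}\,|KaK|^{1/2}.
  \]

  We check that $aX$ is an $S_2$-set. Suppose that $(ax)(ay)=(ax')(ay')$ with
  $x,y,x',y'\in X$, and let $t$ be given by Lemma~\ref{lm-collision}. Write
  $y=s\omega_js'^*$ and $x'=r\omega_ir'^*$. Then
  \[
    y'=(ts)\omega_js'^*,\qquad x=r\omega_i(r't)^*.
  \]
  By uniqueness of these expressions, the four conditions~\eqref{eq-split}
  hold. Hence $t=1$, which means that $x=x'$ and $y=y'$.
\end{proof}

\section{Splittings: basic properties}\label{sec-split}

We now show that $\beta(T)$ is close to $1$ for the groups that will occur as
Levi subgroups.

\begin{lemma}\label{lm-formal}
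  Let $T$ and $H$ be finite groups.
  \begin{enumerate}[label=\textup{(\arabic*)}]
  \item We have $\beta(T)\geq |T|^{-1/2}$.
  \item We have $\beta(H\times H)\geq 1$.
  \item If $N$ is a normal subgroup of $T$, then
    $\beta(T)\geq \beta(N)\beta(T/N)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) The diagonal of $T\times T$ is a splitting.

  (2) Let $D$ be the set of pairs $((s_1,s_2),(s'_1,s'_2))$ with $s_2=s'_1$,
  so that $|D|=|H|^3$. If $t=(t_1,t_2)$ satisfies~\eqref{eq-split}, then the
  first two conditions give $t_2=1$, and the last two give $t_1=1$.

  (3) Let $D_0$ and $D_1$ be splittings of $N$ and $T/N$. Denote by
  $s\mapsto \bar s$ the projection to $T/N$, and let $\sigma$ be a
  set-theoretic section of it. Define $\lambda(s)$ and $\mu(s)$ in $N$ by
  \[
    s=\lambda(s)\sigma(\bar s)=\sigma(\bar s)\mu(s).
  \]
  The set
  \[
    D=\{(s,s')\,\mid\, (\bar s,\bar s')\in D_1,\ (\lambda(s),\mu(s'))\in D_0\}
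  \]
  has $|D_0||D_1|$ elements. Suppose that $t$ satisfies~\eqref{eq-split} for
  $D$. Then $\bar t$ satisfies it for $D_1$, so $t\in N$. It follows that
  $\lambda(ts)=t\lambda(s)$ and $\mu(r't)=\mu(r')t$. Thus $t$
  satisfies~\eqref{eq-split} for $D_0$, and $t=1$.
\end{proof}

A cyclic group of prime order cannot be cut in two by subgroups, so we use
digits instead. It is convenient to absorb a small extra factor at the same
time.

\begin{lemma}\label{lm-digits}
  Let $H$ be an abelian group of order $h$, and let $n\geq h$. Then
  \[
    \beta(H\times \Zz/n\Zz)\geq \bigl(1-\sqrt{h/n}\bigr)^3.
  \]
\end{lemma}

\begin{proof}
  We write the group additively. Let $b=\lfloor \sqrt{n/h}\rfloor$, so that
  $hb^2\leq n$. We only use the classes modulo $n$ of the integers
  \[
    i=i_0+bi_1,\qquad 0\leq i_0<b,\quad 0\leq i_1<hb,
  \]
  which are distinct. Fix a bijection
  $\varphi\colon H\times\{0,\dots,b-1\}\to\{0,\dots,hb-1\}$, and put
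  \[
    D=\{((g,i),(g',i'))\,\mid\, i_1=\varphi(g',i'_0)\}.
  \]
  Then $|D|=(hb)^3$, and $|D|/(hn)^{3/2}=(b\sqrt{h/n})^3$ is at least the
  stated bound.

  Suppose that $t=(t_H,\tau)$ satisfies~\eqref{eq-split}. The elements $s$ and
  $t+s$ have the same digit $i_1$, so $\tau\equiv e\pmod n$ for some integer
  $e$ with $|e|<b$. The elements $r'$ and $r'+t$ have the same component in
  $H$ and the same digit $i_0$, so $t_H=0$ and $\tau\equiv bf\pmod n$ for some
  integer $f$ with $|f|<hb$. Since
  \[
    |e-bf|\leq (b-1)+b(hb-1)=hb^2-1<n,
  \]
  we get $e=bf$. Hence $e=0$ and $t=0$.
\end{proof}

\begin{proposition}\label{pr-split}
  Let $T$ be a finite group with a normal subgroup $M\simeq H\times H$, for
  some group $H$, such that $S=T/M$ is abelian and generated by $d\geq 1$
  elements. Then
  \[
    \beta(T)\geq \max\bigl(|S|^{-1/2},\ 1-3d\,|S|^{-1/(2d^2)}\bigr).
  \]
  In particular, $\beta(T)$ is bounded below by a positive constant depending
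  only on $d$.
\end{proposition}

\begin{proof}
  By Lemma~\ref{lm-formal}, we have $\beta(T)\geq\beta(S)\geq |S|^{-1/2}$.
  Write $S$ as a product of cyclic groups of orders $n_1\geq\dots\geq n_d$,
  and put $R=n_1^{1/d}$, so that $R\geq |S|^{1/d^2}$. Let $S_0$ be the product
  of the factors with $i\geq 2$ and $n_i<R$. Then $|S_0|\leq R^{d-1}=n_1/R$.

  We apply Lemma~\ref{lm-digits} to $S_0\times\Zz/n_1\Zz$, and (with $h=1$) to
  each of the remaining cyclic factors. Each of these groups has
  $\beta\geq(1-R^{-1/2})^3$. Lemma~\ref{lm-formal}\,(3) then gives
  \[
    \beta(S)\geq (1-R^{-1/2})^{3d}\geq 1-3dR^{-1/2},
  \]
  which proves the second bound. That bound is at least $1/2$ unless $|S|$ is
  bounded in terms of $d$, in which case we use the first one.
\end{proof}

\section{Groups of Lie type: sets of square-root size}\label{sec-lie}

We may ignore finitely many groups in the proof of Theorem~\ref{th-main}, by
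adjusting $c$ and $C$. So we can assume that $G$ has the following form. Let
$\bG$ be a simple algebraic group of rank $r$ over $\overline{\Ff}_p$, with a
Steinberg endomorphism $F$. Let $\widehat G$ be the subgroup of $\bG^F$
generated by its unipotent elements, and let $Z=\widehat G\cap Z(\bG)$. Then
$G=\widehat G/Z$. This group does not depend on the isogeny type of $\bG$.

Fix an $F$-stable maximal torus $\bT$ inside an $F$-stable Borel subgroup
$\bB$. Let $\Delta$ be the set of simple roots, which $F$ permutes, and let
$w_0$ be the longest element of the Weyl group. The \emph{parameter}
$q\geq\sqrt2$ is the common absolute value of the eigenvalues of $F$ on the
character group of $\bT$. We put
\[
  \eta=\prod_{i\geq 1}(1-q^{-i}),
\]
and note that $\eta\gg 1$ and $\eta=1-O(1/q)$.

A subset $I\subset\Delta$ defines a parabolic subgroup $\bP=\bL\ltimes\bU$
containing $\bB$, whose Levi subgroup $\bL\supset \bT$ has simple roots $I$.
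We put $\bM=[\bL,\bL]$ and $\bS=\bL/\bM$; the latter is a torus of dimension
$|\Delta\smallsetminus I|$. We will always assume that $I$ is stable under $F$
and under $-w_0$, and we write $M=\bM^F$ and $U=\bU^F$.

We use the following standard facts; see~\cite[Ch.\,1--3]{ca},
\cite[Ch.\,2]{gls} or~\cite[Ch.\,21--26]{mt}.

\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} (Lang--Steinberg) A surjective $F$-equivariant homomorphism
  with connected kernel, defined on an $F$-stable closed subgroup of $\bG$, is
  surjective on $F$-fixed points.

\item\label{L2} We have $\bG^F=\widehat G\,\bT^F$. The integer
  $z=|\bG^F|/|G|$ is $\gcd(r+1,q\mp1)$ in type $A_r$, is $1$ for the Suzuki
  and Ree groups, and is at most $4$ otherwise. In particular $z\leq 2q$, and
  $z\leq 2$ if $r=1$.

\item\label{L3} We have $|U|=q^{\dim\bU}$ and $|\bS^F|\geq(q-1)^{\dim\bS}$.
  Moreover,
  \[
    |\bG^F|=q^{\dim\bG}\prod_{i=1}^r(1-\varepsilon_iq^{-d_i}),
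  \]
  where the $\varepsilon_i$ are roots of unity and the $d_i$ are positive
  integers, none of which occurs more than twice. Hence
  $|\bG^F|\leq \eta^{-2}q^{\dim\bG}$.

\item\label{L4} The element $w_0$ has a representative in $\bG^F$. Any
  representative $a$ normalizes $\bL$ and satisfies $\bP\cap a^{-1}\bP a=\bL$.

\item\label{L5} For $\alpha\in\Delta$, the coordinate along the root subgroup
  of $\alpha$ is a homomorphism $x_\alpha$ from the unipotent radical of $\bB$
  to $\Ga$, and $x_\alpha(tut^{-1})=\alpha(t)x_\alpha(u)$ for $t\in\bT$. If
  $J\subset\Delta$ is an orbit of $F$, then $F$ permutes cyclically the
  factors of the quotient $\Ga^J$ defined by $(x_\alpha)_{\alpha\in J}$. It
  has $q^{|J|}$ fixed points there, and each non-zero one has all its
  coordinates non-zero.
\end{enumerate}

The next statement provides the parabolic subgroup that we need.

\begin{proposition}\label{pr-parabolic}
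  One can choose $\bG$, and a subset $I\subset\Delta$ stable under $F$ and
  $-w_0$, so that the following properties hold.
  \begin{enumerate}[label=\textup{(\arabic*)}]
  \item We have $\min(2,r)\leq \dim\bS\leq 20$.
  \item The group $M$ is contained in $\widehat G$, meets $Z$ trivially, and
    is isomorphic to $H\times H$ for some group $H$. Its order is at least
    $\eta^{8}q^{\dim\bM}$.
  \item There are at least $\eta^{20}|U|$ elements $u\in U$ whose centralizer
    in $\bL$ is $Z(\bG)$.
  \end{enumerate}
\end{proposition}

We first deduce the main results from it.

\begin{proof}[Proof of Theorem~\ref{th-main}, assuming
  Proposition~\ref{pr-parabolic}]
  Let $L=\bL\cap\widehat G$ and let $K=LU/Z$ be the image of
  $\bP\cap\widehat G$ in $G$. By~\ref{L2} and~\ref{L4}, the element $w_0$ has
  a representative in $\widehat G$; let $a$ be its image in $G$. With the
  notation of Section~\ref{sec-cosets}, it follows from~\ref{L4} that
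  \[
    T=T^*=L/Z,\qquad K=T\ltimes U.
  \]
  Since $\bT^F\subset\bL^F$, we have $[\bL^F:L]=[\bG^F:\widehat G]$
  by~\ref{L2}. Using also~\ref{L1}, we get
  \begin{equation}\label{eq-T}
    |T|=\frac{|\bL^F|}{z}=\frac{|M|\,|\bS^F|}{z}.
  \end{equation}
  We now estimate the three factors in Proposition~\ref{pr-coset}.

  \medskip
  \textbf{Step 1} (the double coset). We have $\dim\bG=2\dim\bU+\dim\bL$, and
  $|\bS^F|\geq\eta^{20}q^{\dim\bS}$ since $1-1/q\geq \eta$.
  Lemma~\ref{lm-collision}, \eqref{eq-T} and~\ref{L3} therefore give
  \[
    \frac{|KaK|}{|G|}=\frac{|U|^2|T|}{|G|}
    =\frac{|U|^2\,|M|\,|\bS^F|}{|\bG^F|}\geq \eta^{8+20+2}=\eta^{30}.
  \]

  \textbf{Step 2} (the free elements). Let $u$ be as in
  Proposition~\ref{pr-parabolic}\,(3), let $\ell\in T$, and put
  $\omega=\ell u$. Suppose that $s\omega s'=\omega$ with $s,s'\in T$. We have
  \[
    s\omega s'=(s\ell s')(s'^{-1}us'),
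  \]
  so comparing components in $T\ltimes U$ gives $s'^{-1}us'=u$ and
  $s\ell s'=\ell$. Since $U\cap Z$ is trivial, any lift of $s'$ to $L$
  centralizes $u$, and hence lies in $Z$. Thus $s'=1$, and then $s=1$. So
  $\omega$ is free, and
  \[
    |\Omega|\geq\eta^{20}|K|.
  \]

  \textbf{Step 3} (the splitting). The group $M\simeq H\times H$ embeds in $T$
  as a normal subgroup. The quotient $S=T/M$ is a quotient of a finite
  subgroup of the torus $\bS$, so it is abelian and generated by $20$
  elements. By~\eqref{eq-T}, its order is $|\bS^F|/z$. Treating separately the
  cases $r=1$ and $r\geq2$, we deduce from~\ref{L2}, \ref{L3} and
  Proposition~\ref{pr-parabolic}\,(1) that
  \[
    |S|\geq \frac{(q-1)^2}{2q}\gg q.
  \]
  Proposition~\ref{pr-split}, with $d=20$, shows that $\beta(T)\gg1$ and that
  $\beta(T)\geq 1-O(q^{-1/800})$.

  \medskip
  Proposition~\ref{pr-coset} now yields
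  \[
    M_2(G)\geq \beta(T)\,\eta^{35}\,|G|^{1/2}.
  \]
  Both lower bounds in the theorem follow, since $\eta\gg1$ and
  $\eta=1-O(1/q)$. The upper bound holds in every finite group.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-simple}]
  Only the lower bound needs a proof. A large finite simple group is cyclic of
  prime order, alternating, or of Lie type. In the first case, we use a Sidon
  set of size $\gg p^{1/2}$ in the integers between $1$ and $p/2$, which
  exists by Erd\H{o}s and Tur\'an~\cite{et}. The second case is known
  (see~\cite{bt}, or Remark~\ref{rm-coset}). The third is
  Theorem~\ref{th-main}.
\end{proof}

When the rank is bounded, the Borel subgroup is enough.

\begin{proof}[Proof of Proposition~\ref{pr-parabolic} for $r\leq 20$]
  We take $I=\emptyset$. Then $\bL=\bS=\bT$ and $M$ is trivial, so~(1) and~(2)
  hold. The map $(x_\alpha)_{\alpha\in\Delta}$ from $\bU$ to $\Ga^\Delta$ is
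  surjective, and its kernel is a product of root subgroups, hence is
  connected. By~\ref{L1} and~\ref{L5}, the proportion of $u\in U$ such that
  $x_\alpha(u)\neq0$ for all $\alpha\in\Delta$ is
  \[
    \prod_J(1-q^{-|J|})\geq\eta^{20},
  \]
  where $J$ runs over the orbits of $F$ on $\Delta$. If $t\in\bT$ centralizes
  such an element, then $\alpha(t)=1$ for all $\alpha\in\Delta$, and so
  $t\in Z(\bG)$.
\end{proof}

This covers all the exceptional groups, including the triality, Suzuki and Ree
groups. The remaining case is treated in the next section.

\section{Complements on classical groups}\label{sec-classical}

We now prove Proposition~\ref{pr-parabolic} for $r>20$. The Borel subgroup is
no longer suitable, because for fixed $q$ its big cell has a density which is
exponentially small in $r$. We use instead a parabolic subgroup with a bounded
number of blocks. The large blocks all have the same size, so that they can be
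split in pairs.

We begin with a lemma of linear algebra. For $m\geq 1$, let
$\bV\subset\GL_{4m+1}$ be the group of block upper triangular matrices
$v=(v_{ij})_{1\leq i,j\leq 5}$, with blocks of sizes $(m,m,m,m,1)$, whose
diagonal blocks are identity matrices. We call $v\in \bV$ \emph{generic} if
$v_{12}$, $v_{23}$ and $v_{34}$ are invertible and the column vector $v_{15}$
is a cyclic vector for the matrix
\[
  Y=v_{13}v_{23}^{-1}v_{12}^{-1}.
\]

\begin{lemma}\label{lm-generic}
  \begin{enumerate}[label=\textup{(\arabic*)}]
  \item An invertible block diagonal matrix which commutes with a generic
    element of $\bV$ is scalar.
  \item For $Q\in\{q,q^2\}$, the proportion of generic elements in
    $\bV(\Ff_Q)$ is at least $\eta^4$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) If $\diag(s_1,\dots,s_5)$ commutes with $v$, then $s_iv_{ij}=v_{ij}s_j$
  for all $i<j$. Hence $s_1$ commutes with $Y$, and $s_1v_{15}=s_5v_{15}$,
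  where $s_5$ is a scalar. Since the vectors $Y^kv_{15}$ span the whole space,
  $s_1$ is the scalar $s_5$. The matrices $s_2$, $s_3$, $s_4$ are conjugate to
  $s_1$ by means of $v_{12}$, $v_{23}$, $v_{34}$, so they are equal to the
  same scalar.

  (2) A uniform matrix of size $m$ over $\Ff_Q$ is invertible with probability
  $\prod_{i=1}^m(1-Q^{-i})\geq\eta$. Fix invertible $v_{12}$, $v_{23}$ and
  $v_{34}$. Then $Y$ and $w=v_{15}$ are uniform and independent. If we
  condition on linearly independent values of $w,Yw,\dots,Y^{k-1}w$, then $Y$
  is constrained only on the span of the first $k-1$ of these vectors, so
  $Y^kw$ is uniform. Hence $w$ is cyclic with probability
  $\prod_{i=1}^m(1-Q^{-i})\geq \eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr-parabolic} for $r>20$]
  We take for $\bG$ one of the groups $\SL_n$, $\Sp_n$ or $\SO_n$. In
  characteristic $2$, the last one means the identity component of the
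  orthogonal group, and we may assume that $n$ is even, since the simple
  groups of types $B_r$ and $C_r$ are then isomorphic. We use the usual
  antidiagonal forms, so that $\bB$ and $\bT$ consist of the upper triangular
  and diagonal matrices in $\bG$, and $Z(\bG)$ consists of scalars. The simple
  roots $\alpha_1,\dots,\alpha_r$ satisfy $\alpha_i(t)=t_i/t_{i+1}$ for $i<r$,
  and also for $i=r$ if $\bG=\SL_n$.

  Let $F_q$ be the map that raises all entries to the power $q$. For $\SL_n$,
  let $\gamma$ be the involution $g\mapsto W\,{}^tg^{-1}W$, where $W$ is the
  antidiagonal permutation matrix; it exchanges $\alpha_i$ and $\alpha_{n-i}$.
  Then $F$ is either $F_q$, or $F_q\circ\gamma$ (the unitary case), or, for
  $\SO_{2r}$, the composite of $F_q$ with the exchange of the coordinates $r$
  and $r+1$.

  Put $m=\lfloor (n-4)/8\rfloor$, so that $m\geq 2$ and $4\leq n-8m\leq 11$.
  For $\Sp_n$ and $\SO_n$, let
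  \[
    \Delta_0=\{\alpha_i\,\mid\, 1\leq i\leq 4m\},\qquad
    I=\{\alpha_i\,\mid\, 1\leq i\leq 4m,\ m\nmid i\}.
  \]
  For $\SL_n$, we add to each of these two sets its image under $\gamma$. Put
  $\Delta_1=\Delta\smallsetminus\Delta_0$. The sets $I$, $\Delta_0$ and
  $\Delta_1$ are stable under $F$ and $-w_0$. This is clear for $\SL_n$. In
  the other cases, these maps can only move $\alpha_{r-1}$ and $\alpha_r$, and
  $4m\leq r-2$.

  \medskip
  (1) We have $|\Delta_1|\leq 10$, and $\Delta_0\smallsetminus I$ has $4$ or
  $8$ elements. Hence $4\leq \dim\bS\leq 18$.

  \medskip
  (2) The group $\bL$ consists of the block diagonal matrices in $\bG$ with
  blocks of sizes
  \[
    (m,m,m,m,1,\dots,1,m,m,m,m).
  \]
  For $\Sp_n$ and $\SO_n$, the last four blocks are determined by the first
  four. Thus $M$ is isomorphic to $\SL_m(q)^8$ in the linear case, to
  $\SL_m(q^2)^4$ in the unitary case, and to $\SL_m(q)^4$ otherwise. Each of
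  these groups is of the form $H\times H$ and has order at least
  $\eta^8q^{\dim\bM}$. It is generated by unipotent elements, so
  $M\subset\widehat G$. It fixes the basis vector of index $4m+1$, so it
  contains no scalar other than $1$.

  \medskip
  (3) The group $\bP$ preserves the span of the first $4m+1$ basis vectors.
  Taking the upper left corner therefore defines a homomorphism
  $\rho\colon\bP\to\GL_{4m+1}$. It maps the root subgroups of $\bU$ whose
  roots are combinations of $\alpha_1,\dots,\alpha_{4m}$ isomorphically to the
  root subgroups of $\bV$, and it is trivial on the other root subgroups of
  $\bU$. Consider the homomorphism $\pi$ defined on $\bU$ by
  \[
    \pi(u)=
    \begin{cases}
      \bigl(\rho(u),\rho(\gamma(u)),(x_\alpha(u))_{\alpha\in\Delta_1}\bigr)
      \in\bV\times\bV\times\Ga^{\Delta_1}&\text{ if }\bG=\SL_n,\\[2pt]
      \bigl(\rho(u),(x_\alpha(u))_{\alpha\in\Delta_1}\bigr)
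      \in\bV\times\Ga^{\Delta_1}&\text{ otherwise.}
    \end{cases}
  \]
  The components of $\pi$ involve disjoint sets of roots. So $\pi$ is
  surjective, and its kernel is the product of the remaining root subgroups,
  which is connected and $F$-stable. By~\ref{L1}, if $u$ is uniform in $U$,
  then $\pi(u)$ is uniform among the $F$-fixed points of the target.

  Outside the unitary case, $F$ acts as $F_q$ on each factor $\bV$. In the
  unitary case, it acts on $\bV\times\bV$ by $(v,v')\mapsto(F_q(v'),F_q(v))$.
  Its fixed points are then the pairs $(v,F_q(v))$ with $v\in\bV(\Ff_{q^2})$,
  and $F_q(v)$ is generic if $v$ is. Call $u\in U$ \emph{good} if the
  components of $\pi(u)$ in $\bV$ are generic and $x_\alpha(u)\neq0$ for all
  $\alpha\in\Delta_1$. By Lemma~\ref{lm-generic}\,(2) and~\ref{L5}, the
  proportion of good elements is at least $\eta^{8}\cdot\eta^{10}\geq\eta^{20}$
  in all cases.

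  Finally, suppose that $\ell\in\bL$ centralizes a good element $u$. By
  Lemma~\ref{lm-generic}\,(1), the matrix $\rho(\ell)$ is scalar, and so is
  $\rho(\gamma(\ell))$ if $\bG=\SL_n$. Hence all blocks of $\ell$ are scalar,
  so that $\ell\in\bT$, and $\alpha(\ell)=1$ for $\alpha\in\Delta_0$.
  By~\ref{L5}, we also have $\alpha(\ell)=1$ for $\alpha\in\Delta_1$.
  Therefore $\ell\in Z(\bG)$.
\end{proof}

This completes the proof of Theorem~\ref{th-main}.

\appendix
\section{Non-technical overview: the case of \texorpdfstring{$\PSL_2(q)$}{PSL(2,q)}}

We describe here an explicit version of the construction for $G=\PSL_2(q)$,
which does not depend on the rest of the paper and gives a better error term.
Put
\[
  e=\gcd(2,q-1),\qquad n=(q-1)/e,\qquad b=\lfloor\sqrt n\rfloor,
\]
so that $|G|=q(q^2-1)/e$. For $s,u\in\Ff_q^\times$, let $g(s,u)\in G$ be the
class of the matrix
\[
  \begin{pmatrix}0&-1/s\\ s&u\end{pmatrix}.
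\]
Fix a generator $\xi$ of $\Ff_q^\times$. Since the product of $su$ and $s/u$
is a square, we can write
\[
  su=\xi^{\varepsilon+ei},\qquad s/u=\xi^{\varepsilon+ej},
\]
with $0\leq\varepsilon<e$ and $i,j\in\Zz/n\Zz$. Every triple
$(\varepsilon,i,j)$ occurs, and it determines $(s,u)$ up to a common sign. So
these triples parameterize the elements $g(s,u)$ of $G$.

\begin{proposition}
  Let $A$ be the set of the elements $g(s,u)$ for which $i-bj$ is congruent
  modulo $n$ to one of $0,1,\dots,b-1$. Then $A$ is an $S_2$-set in
  $\PSL_2(q)$, and
  \[
    |A|=(q-1)\bigl\lfloor\sqrt{(q-1)/e}\bigr\rfloor
    =(1-O(q^{-1/2}))\,|G|^{1/2}.
  \]
\end{proposition}

\begin{proof}
  The size of $A$ is $enb$, as claimed. We have
  \[
    g(s_1,u_1)\,g(s_2,u_2)=\pm
    \begin{pmatrix}
      -s_2/s_1&-u_2/s_1\\ u_1s_2&u_1u_2-s_1/s_2
    \end{pmatrix}.
  \]
  Ratios of entries of this matrix give $s_1u_1$ and $s_2/u_2$. The square of
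  the first entry is
  \[
    \frac{(s_2u_2)(s_2/u_2)}{(s_1u_1)(s_1/u_1)}.
  \]
  Hence the product determines $\varepsilon_1$, $i_1$, $\varepsilon_2$, $j_2$
  and $i_2-j_1$.

  Two pairs in $A\times A$ with the same product can therefore only differ by
  the addition of the same element $\tau\in\Zz/n\Zz$ to $j_1$ and to $i_2$.
  Comparing the second factors, we can represent $\tau$ by an integer with
  $|\tau|<b$. Comparing the first factors, we see that $b\tau$ is congruent
  modulo $n$ to an integer of absolute value less than $b$. If $\tau\neq0$,
  this is impossible, since $b\leq|b\tau|\leq b^2-b\leq n-b$. So the two pairs
  are equal.
\end{proof}

\end{document}
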